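# The Exact Approximability of $\ell_p$ Low-Rank Approximation for Large $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study polynomial-time approximation of a matrix by one of rank at most $k$ under the entrywise $\ell_p$ error, where $2<p<\infty$ and $k$ is part of the input. Let $\gamma_p$ be the $L_p$ norm of a standard Gaussian, so that $\gamma_p^2=p/e+O(1)$. For every $p$ above an absolute constant we give a $(\gamma_p^2+\varepsilon)$-approximation, and for every $p>2$ we give a $(\gamma_p^2+O(1))$-approximation. The rank is never increased. We also show that the ratio $\gamma_p^2-\varepsilon$ is NP-hard for every $p>2$.

## 1 Introduction

Low-rank approximation asks for a matrix of rank at most $k$ that is close to a given $n\times m$ matrix $A$. For the Frobenius norm, the singular value decomposition (SVD) answers this exactly. Here we measure the error in the entrywise $\ell_p$ norm with $p>2$, which puts more weight on badly fitted entries.

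Chierichetti, Gollapudi, Kumar, Lattanzi, Panigrahy and Woodruff [6] gave the first guarantees valid for all $p\ge1$. With output rank $k$, they achieve the ratio $\mathrm{poly}(k)$ in time $(k\log n)^k\,\mathrm{poly}(nm)$, and the ratio $(k\log m)^{O(p)}$ in polynomial time. Their algorithms start by selecting columns of $A$, and that step already loses a power of $k$. We ask for the best ratio that any polynomial-time algorithm can achieve.

### 1.1 Our Contributions

Let $\gamma_p=(\mathbf E|g|^p)^{1/p}$ for a standard Gaussian $g$, and let $\mathrm{opt}$ be the least error of a matrix of rank at most $k$.

**Theorem 1.** *There are absolute constants $C$ and $p_0$ with the following property. For every fixed $2<p<\infty$ and $\varepsilon>0$, there is a randomized polynomial-time algorithm that, given $A$ and $k$, outputs $U\in\mathbb R^{n\times k}$ and $V\in\mathbb R^{k\times m}$ such that, with probability at least $9/10$,*
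$$|A-UV|_p\le\begin{cases}(\gamma_p^2+\varepsilon)\,\mathrm{opt}&\text{if }p\ge p_0,\\ (\gamma_p^2+C)\,\mathrm{opt}&\text{otherwise.}\end{cases}$$

**Theorem 2.** *For every fixed $2<p<\infty$ and $\varepsilon>0$, it is NP-hard to approximate $\mathrm{opt}$ within a factor $\gamma_p^2-\varepsilon$.*

Thus, unless $\mathrm{NP}\subseteq\mathrm{BPP}$, the approximability threshold is exactly $\gamma_p^2$ for every $p\ge p_0$. For $2<p<p_0$ we determine it only up to an additive constant. The $p_0$ given by our proof is very large, and we have not computed it.

The algorithm has three parts. Section 3 uses cutting planes to find a matrix near $A$ that is an average of rank-$k$ matrices with small weighted variance. Section 4 rounds this matrix with Gaussian projections, which gives the ratio $\gamma_p^2+O(1)$. For large $p$ this rounding already beats $\gamma_p^2$, except when exactly one dimension must be removed. Section 5 chooses that dimension by descent on a potential function.

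### 1.2 Related Work

For $p>2$, the published polynomial-time ratios with output rank $k$ that we know of all grow with $k$. Dan et al. [7] showed that the best $k$ columns give the ratio $(k+1)^{1-1/p}$, and that this is tight. Woodruff and Yasuda [18] obtained $O(k^{1/2-1/p})$ with $O(k\log m)$ columns, and $1+\varepsilon$ with a still larger rank. In time $(nm)^{\mathrm{poly}(k/\varepsilon)}$, Ban et al. [2] obtained $3+\varepsilon$, and Anderson, Bakshi and Hopkins [1] obtained $1+\varepsilon$ for even $p$. For $p<2$, see [2, 13].

In subspace approximation, the error in each row is Euclidean. That problem admits Gaussian-type rounding of a convex relaxation [8, 15], and it is NP-hard to approximate within $\gamma_p-\varepsilon$ [9]. Theorem 2 is a short reduction from the latter result.

We borrow several other ideas. The variance in Section 3.1 is that of the best unbiased rank-$k$ estimator of a matrix [3, 4, 17]. Algorithm 1 follows the round-or-cut method [5], with the update rule of [11]. Following Hessian directions while a smoothing parameter decreases is in the spirit of [12, 14].

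## 2 Background

We write $|M|_p$ for the entrywise norm and $|x|$ for the Euclidean norm. Let $A=A^\star+\Delta$, where $A^\star$ has rank at most $k$ and $|\Delta|_p=\mathrm{opt}$. We call the problem $k$-$\mathsf{LRA}_p$ and assume $k\ge1$.

The index $i$ always denotes a row and $j$ a column. Given positive probability vectors $\mu$ and $\nu$, the symbol $\mathbb E$ averages over independent $i\sim\mu$ and $j\sim\nu$, and $\|a\|_q=(\mathbb E|a_{ij}|^q)^{1/q}$. The symbol $\mathbf E$ is an expectation over Gaussians.

Write $\gamma=\gamma_p$. By Stirling's formula, $\gamma^p=(\sqrt2+o(1))(p/e)^{p/2}$ as $p\to\infty$. In particular $\gamma^2\ge p/e$ for large $p$. The letters $C$ and $c$ denote positive constants independent of $p$ and of the input.

We describe the algorithms in exact arithmetic. We treat the SVD, convex programs, and Gaussian integrals in at most two variables as polynomial-time primitives. The guarantees all have slack, so computing these to polynomially many bits suffices.

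We will use the function
$$\varphi(a)=\max(1,|a|)^p+\tfrac p2\min(1,a^2),\qquad \varphi'(a)=pa\max(1,|a|)^{p-2}.$$

**Lemma 3.** *For all real $t$ and $a$, $\ |t|^p\ge\varphi(a)+\varphi'(a)(t-a)+\frac p2\big((t-a)^2-1\big)$.*

*Proof.* Let $h=\max(1,|a|)$. Convexity in $t^2$ gives $|t|^p\ge h^p+\frac p2h^{p-2}(t^2-h^2)$. For $|a|\le1$ this is the claim. For $|a|>1$, substitute $t^2-a^2=2a(t-a)+(t-a)^2$ and use $h\ge1$. ∎

## 3 A $\mathrm{poly}(nm)$-time reduction from $k$-$\mathsf{LRA}_p$ to rounding

### 3.1 The variance of a matrix

Given $\mu$ and $\nu$, put $\hat X_{ij}=X_{ij}(\mu_i\nu_j)^{-1/p}$, so that $\|\hat X\|_p=|X|_p$. With $\beta=\frac12-\frac1p$ we have $\|\hat X\|_2=|D_\mu^\beta XD_\nu^\beta|_2$, where $D_\mu=\mathrm{diag}(\mu)$.

Let $M$ have rank $d>k$. The SVD of $D_\mu^\beta MD_\nu^\beta$ gives
$$\hat M_{ij}=\sum_{l=1}^d\sigma_lu_{il}v_{jl},\qquad \mathbb E\,u_iu_i^T=\mathbb E\,v_jv_j^T=I,\qquad\sigma_1\ge\dots\ge\sigma_d>0.$$
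There is a unique $\kappa>0$ for which the numbers $\theta_l=\min(1,\sigma_l/\kappa)$ sum to $k$. Define
$$\Theta=\mathrm{diag}(\theta_l),\qquad s=\mathrm{tr}\,\Theta(I-\Theta),\qquad \mathcal V=\kappa^2s,\qquad\Gamma_{ij}=\kappa\,u_i^T(I-\Theta)v_j .$$
Since $\theta_{k+1}\le k/(k+1)$, we have
$$\kappa s\ge\sigma_{k+1}/(k+1).\tag{1}$$

**Lemma 4.** *Every $B$ of rank at most $k$ satisfies $\|\hat B-\hat M\|_2^2\ge\mathcal V+2\,\mathbb E[\Gamma(\hat B-\hat M)]$.*

*Proof.* The weighted singular values of $\hat M+\Gamma$ are $\max(\sigma_l,\kappa)$, and at most $k$ of them exceed $\kappa$. Hence $\|\hat M+\Gamma-\hat B\|_2^2\ge(d-k)\kappa^2=\kappa^2\sum_l(1-\theta_l)$. Expand the left side and use $\|\Gamma\|_2^2=\kappa^2\sum_l(1-\theta_l)^2$. ∎

Next we choose weights that spread the variance evenly.

**Lemma 5.** *For $0<\eta<1$, one can compute in polynomial time $\mu$ and $\nu$ such that, for all $i$ and $j$,*
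$$\mu_i\ge\tfrac{\eta}{2n},\quad\nu_j\ge\tfrac\eta{2m},\quad u_i^T\Theta(I-\Theta)u_i\le(1+\eta)s,\quad v_j^T\Theta(I-\Theta)v_j\le(1+\eta)s .$$

*Proof.* We first show that $\sqrt{\mathcal V}$ is concave in $(\mu,\nu)$. Put $c_l=(1-\theta_l)/\sqrt s$. Let $\sigma'$ be any positive vector, with associated quantities $\kappa',\theta',s',\mathcal V'$. Then
$$\sum_l(1-\theta_l)\theta_l'=k-\langle\theta,\theta'\rangle\ge\tfrac12(s+s')\ge\sqrt{ss'} .$$
As $\sigma_l'\ge\kappa'\theta_l'$, this gives $\sqrt{\mathcal V'}\le\sum_lc_l\sigma_l'$, with equality at $\sigma'=\sigma$.

The $c_l$ are nonnegative and nondecreasing. So $\sum_lc_l\sigma_l'$ is a nonnegative combination of tail sums $\sum_{l>h}\sigma_l'$. When $\sigma'$ comes from weights $(\mu',\nu')$, the factorization formula for the nuclear norm expresses such a tail sum as
$$\min_{\mathrm{rank}B\le h}\ \ \min_{M-B=YZ^T}\ \tfrac12\big(|D_{\mu'}^\beta Y|_2^2+|D_{\nu'}^\beta Z|_2^2\big).$$
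This is concave in $(\mu',\nu')$ because $0<2\beta<1$. Hence $\sqrt{\mathcal V}$ is a minimum of concave functions.

As a function of $\sigma$, $\sqrt{\mathcal V}$ is symmetric and has the continuous supergradient $(c_l)$, so it is differentiable. The chain rule for spectral functions [10] gives
$$\frac{\partial\log\sqrt{\mathcal V}}{\partial\log\mu_i}=\beta\mu_i\,\frac{u_i^T\Theta(I-\Theta)u_i}s .$$
Now maximize the strictly concave function $\log\sqrt{\mathcal V}+\beta\eta\big(\frac1n\sum_i\log\mu_i+\frac1m\sum_j\log\nu_j\big)$ over pairs of probability vectors. At the maximizer,
$$\mu_i\,u_i^T\Theta(I-\Theta)u_i/s+\eta/n=(1+\eta)\mu_i,$$
where the multiplier $1+\eta$ is found by summing over $i$. This proves both claims for rows. Columns are symmetric. ∎

### 3.2 Rounding or cutting

**Definition 6 (Fractional instance).** A fractional instance consists of weights $\mu,\nu$, real offsets $a_{ij}$, vectors $u_i,v_j$, and a diagonal matrix $\Theta$ with diagonal entries in $(0,1)$ and integer trace. With $s=\mathrm{tr}\,\Theta(I-\Theta)$, we require
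$$\mathbb E\,u_iu_i^T\preceq I,\quad\mathbb E\,v_jv_j^T\preceq I,\quad u_i^T\Theta(I-\Theta)u_i\le s,\quad v_j^T\Theta(I-\Theta)v_j\le s.$$
A *rounding* is a matrix $\Xi$ of rank at most $\mathrm{tr}\,\Theta$. Its *noise* is $\|s^{-1/2}u_i^T(\Theta-\Xi)v_j\|_p$ and its *cost* is $\|a_{ij}+s^{-1/2}u_i^T(\Theta-\Xi)v_j\|_p$. The *value* of the instance is $\lambda=(\mathbb E\varphi(a_{ij}))^{1/p}$.

Since $\lambda\ge\max(1,\|a\|_p)$, every rounding satisfies
$$\text{cost}\le\lambda+\text{noise}\le(1+\text{noise})\lambda.\tag{2}$$

**Algorithm 1** (Round or cut). The input is $A$ and $k$, with $\mathrm{opt}\le1$. The parameters are $\eta\le1/(2p)$ and a step size $\zeta$. Start from $E=0$ and repeat:

1. If $|E|_p>1+\eta$, let $g$ be a linear functional of norm $1$ on $\ell_p$ with $g(E)=|E|_p$, and go to Step 5.
2. Let $M=A-E$. If its rank-$k$ truncated SVD $M_k$ satisfies $|M-M_k|_2\le\eta$, return $M_k$.
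3. Apply Lemma 5 to $M$. Set $\omega=(1+\eta)\sqrt{\mathcal V}$, $a=\hat E/\omega$, and $\Lambda=\omega(\mathbb E\varphi(a))^{1/p}$.
4. If $(1-p\eta)\Lambda^p\le1+\eta$, round $M$ as described below and return. Otherwise let $g(X)=\mathbb E\big[(\omega^{p-1}\varphi'(a)-p\omega^{p-2}\Gamma)\hat X\big]$.
5. View $g$ as a matrix and set $E\leftarrow E-\zeta g/|g|_2$.

To round in Step 4, keep the singular components with $\theta_l=1$. The remaining coordinates, with $u_i$ and $v_j$ divided by $\sqrt{1+\eta}$, form a fractional instance of value $\Lambda/\omega$. Given a rounding $\Xi$, replace the block $\kappa\Theta$ of $\hat M$ on these coordinates by $\kappa\Xi$. The resulting matrix $B$ has rank at most $k$, and $|A-B|_p=\omega\cdot\text{cost}$.

**Proposition 7.** *Suppose that every fractional instance can be rounded, with constant probability, at cost at most $(\rho+\eta)\lambda$. Suppose this takes time polynomial in the size of the instance, $1/\eta$, $1/\min_i\mu_i$ and $1/\min_j\nu_j$. Then $k$-$\mathsf{LRA}_p$ has a polynomial-time $(\rho+\varepsilon)$-approximation.*

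*Proof.* The SVD determines $\mathrm{opt}$ within a factor $\sqrt{nm}$ and solves the case $\mathrm{opt}=0$. We try $O(\eta^{-1}\log nm)$ scalings of $A$, one of which has $1/(1+\eta)\le\mathrm{opt}\le1$. We cap the number of iterations in each run and keep the best output.

For the correct scaling, Step 2 returns error at most $1+2\eta$. Step 4 returns error at most $(\rho+\eta)\Lambda$, where $\Lambda\le1+O(\eta)$. The cost is computable, so repeating the rounding raises its success probability to $9/10$.

It remains to bound the number of iterations. We claim that Step 5 always has $g(\Delta-E)\le-\zeta|g|_2$, for some $\zeta=1/\mathrm{poly}(nm/\eta)$. This is immediate after Step 1.

After Step 4, apply Lemma 3 with $t=\hat\Delta_{ij}/\omega$, multiply by $\omega^p$, and average. Then apply Lemma 4 to $B=A^\star$, for which $B-M=E-\Delta$. Since $\mathcal V\ge(1-2\eta)\omega^2$ and $\omega\le\Lambda$, we get
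$$1\ge|\Delta|_p^p\ge(1-p\eta)\Lambda^p+g(\Delta-E).$$
The test in Step 4 failed, so $\Lambda>1$ and $g(\Delta-E)\le-\eta\Lambda^p/4$. By Hölder's inequality and (1),
$$|g|_2\le\omega^{p-1}\|\varphi'(a)\|_{p/(p-1)}+p\omega^{p-2}\kappa\sqrt d\le p\Lambda^p\big(1+\sqrt d\,(k+1)/\sigma_{k+1}\big).$$
Step 2 did not return and the weights are bounded below, so $\sigma_{k+1}\ge1/\mathrm{poly}(nm/\eta)$. This proves the claim.

Each update therefore decreases $|\Delta-E|_2^2$ by at least $\zeta^2$. This quantity starts at no more than $nm$, so there are at most $nm/\zeta^2$ iterations. ∎

## 4 A $(\gamma_p^2+O(1))$-approximation for $k$-$\mathsf{LRA}_p$

### 4.1 Rounding with a random projection

Fix a fractional instance and a threshold $\delta\le1/2$. Let $J$ be the projection onto the coordinates with $1-\theta_l\le\delta$. Put
$$H=J(I-\Theta),\quad\Theta_0=(I-J)\Theta,\quad t_1=\mathrm{tr}H,\quad t_0=\mathrm{tr}\,\Theta_0,\quad T=t_1-t_0 .$$
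Then $T=\mathrm{rank}\,J-\mathrm{tr}\,\Theta$ is an integer. Moreover
$$(1-\delta)t_1\le s\le t_0+t_1,\qquad(1-\delta)\,u_i^THu_i+\delta\,u_i^T\Theta_0u_i\le s,\tag{3}$$
and the same holds for $v_j$.

Let $\Pi$ be an orthogonal projection of rank $T'\ge T$ inside the range of $J$. Then $\Xi=J-\Pi$ is a rounding, and
$$s^{-1/2}u_i^T(\Theta-\Xi)v_j=b_{ij}+s^{-1/2}\langle\Pi u_i,\Pi v_j\rangle,\qquad b_{ij}=s^{-1/2}u_i^T(\Theta_0-H)v_j.\tag{4}$$
By (3) and Cauchy–Schwarz, $|b_{ij}|\le\sqrt s/\delta$.

Let $\gamma_{p,T'}$ be the $L_p$ norm of the length of a standard Gaussian vector in $\mathbb R^{T'}$. We have $\gamma_{p,T'}^p=2^{p/2}\Gamma(\frac{p+T'}2)/\Gamma(\frac{T'}2)$, with $\Gamma$ here the gamma function. Hence $\gamma_{p,T'}^2\le C(p+T')$, and $\gamma_{p,T'}=(1+o(1))\gamma$ when $T'$ is bounded.

**Lemma 8.** *There is an absolute constant $\delta_0>0$ such that the following holds when $\delta\le\delta_0$, $t_1\ge1$ and $1\le T'\le3t_1$. One can sample $\Pi$ so that, with probability at least $1/3$, it has rank $T'$ and both $(\mathbb E|\Pi u_i|^p)^{2/p}$ and $(\mathbb E|\Pi v_j|^p)^{2/p}$ are at most*
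$$4^{2/p}(1+C\sqrt\delta)\,\gamma_{p,T'}^2\,s/t_1 .$$

*Proof.* Let $X=(H/t_1)^{1/2}G$, where $G$ is standard Gaussian with $T'$ columns. Let $\Pi$ project onto the column span of $X$.

For a unit vector $y$, $|Xy|^2$ is a weighted average of independent squared Gaussians, with weights at most $\delta/t_1$. Bernstein's inequality and a $\frac14$-net of size $9^{T'}$ [16] give $\|X^TX-I\|_{\rm op}\le C\sqrt\delta$ with probability $0.9$. In that event $|\Pi u|^2\le(1+C\sqrt\delta)|X^Tu|^2$ for all $u$.

By (3), $X^Tu_i$ and $X^Tv_j$ have independent Gaussian coordinates of variance at most $s/((1-\delta)t_1)$. Apply Markov's inequality to $\mathbb E|X^Tu_i|^p+\mathbb E|X^Tv_j|^p$. ∎

**Lemma 9.** *For every $p>2$, one can find with constant probability a rounding of noise at most $C_0\big(\sqrt p+p/\sqrt{\max(s,1)}\big)$, where $C_0\ge1$ is absolute.*

*Proof.* Take $\delta=\delta_0$.

**Case $s\le2p$.** If $T\le0$, take $\Pi=0$, which gives noise at most $\sqrt s/\delta_0$. If $T\ge1$, then (3) gives $s\le2t_1$ and $1\le T\le t_1\le2s$. Lemma 8 with $T'=T$ and (4) give noise $O(\sqrt s+p/\sqrt s)$.

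**Case $s>2p$.** We remove extra dimensions and use them to sketch the residual. If $t_1\le s/4$, take $T'=0$ and $\Pi=0$. Otherwise apply Lemma 8 with $T'=\lceil2t_1\rceil$. In both cases $N=T'-T\ge s/2$ by (3).

The residual $\Theta-(J-\Pi)$ equals $F_1F_2^T$, where
$$F_1=[\Pi,\ \Theta_0^{1/2},\ H^{1/2}],\qquad F_2=[\Pi,\ \Theta_0^{1/2},\ -H^{1/2}].$$
By (3) and Lemma 8, $(\mathbb E|F_1^Tu_i|^p)^{1/p}$ and $(\mathbb E|F_2^Tv_j|^p)^{1/p}$ are $O(\sqrt s)$. Let $G$ be a fresh Gaussian matrix with $N$ columns, and set
$$\Xi=J-\Pi+F_1GG^TF_2^T/N .$$
Its rank is at most $\mathrm{rank}\,J-T'+N=\mathrm{tr}\,\Theta$. Each $u_i^T(\Theta-\Xi)v_j$ is an average of $N\ge p$ independent centered products of two Gaussians. By Bernstein's inequality, its $L_p$ norm over $G$ is at most $C|F_1^Tu_i||F_2^Tv_j|\sqrt{p/N}$. Markov's inequality gives noise $O(\sqrt p)$. ∎

### 4.2 Reducing to a single dimension

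Now let $p$ be large. Set $s_0=100C_0^2$, $K=100\sqrt{s_0}$ and $\delta=K/p$. We call the instance *critical* if $s<s_0$, $T=1$ and $t_0<1/2$.

**Lemma 10.** *For large $p$, a noncritical instance can be rounded at cost at most $\gamma^2\lambda$ with constant probability.*

*Proof.* By (2), noise at most $\gamma^2-1$ suffices. If $s\ge s_0$, Lemma 9 gives noise at most $C_0\sqrt p+p/10$, which is enough.

Let $s<s_0$. Then $|b_{ij}|\le p/100\le0.028\gamma^2$, which settles the case $T\le0$. For $T\ge1$ we have $T\le2s_0$, so Lemma 8 with $T'=T$ gives noise at most
$$0.028\gamma^2+(1+o(1))\gamma^2\sqrt s/t_1 .$$
Here $\sqrt s/t_1\le\sqrt{T+2t_0}/(T+t_0)$. This is at most $1/\sqrt2$ if $T\ge2$, and at most $0.943$ if $T=1$ and $t_0\ge1/2$. ∎

For a critical instance, define
$$\Sigma=H/t_1,\qquad\psi=p|\Sigma|_2,\qquad\tilde u_i=s^{-1/4}Ju_i,\qquad\tilde v_j=s^{-1/4}Jv_j .$$
By (4), each nonzero $x$ in the range of $J$ gives a rounding of cost
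$$\big\|a_{ij}+b_{ij}+\langle\tilde u_i,x\rangle\langle\tilde v_j,x\rangle/|x|^2\big\|_p.\tag{5}$$
We have $1/2\le s\le2$, and all entries of $H+\Theta_0$ are at most $1/2$. Hence $u_i^T(H+\Theta_0)u_i\le2s$, and likewise for $v_j$. It follows that
$$|b_{ij}|\le3,\qquad\mathbb E\,b_{ij}^2\le C(t_0^2+\psi^2/p^2),\qquad\mathbb E\,\tilde u_i\tilde u_i^T\preceq2I,\qquad\mathbb E\,\tilde v_j\tilde v_j^T\preceq2I.\tag{6}$$

Let $\alpha_i=\tilde u_i^T\Sigma\tilde u_i$. Since $u_i^THu_i\le s+u_i^TH^2u_i$,
$$\alpha_i\le\frac{\sqrt{1+2t_0}}{1+t_0}+\delta_i\le1-\frac{t_0^2}5+\delta_i,\qquad\text{where }\delta_i=\frac{u_i^TH^2u_i}{t_1\sqrt s}.$$
Here $0\le\delta_i\le C/p$ and $\mathbb E\delta_i\le C\psi^2/p^2$. Using $e^{p\delta_i/2}\le1+Cp\delta_i$, we get
$$\alpha_i\le1+C/p,\qquad\mathbb E\alpha_i^{p/2}\le e^{-pt_0^2/10}\min\big(C,\,1+C\psi^2/p\big).\tag{7}$$
The same bounds hold for $\alpha_j=\tilde v_j^T\Sigma\tilde v_j$.

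**Lemma 11.** *For a critical instance, with constant probability the choice $x\sim N(0,\Sigma)$ has cost at most*
$$\lambda+3+\gamma^2\Big(\frac{Ce^{-pt_0^2/10}}{1+\psi}\Big)^{2/p}.$$

*Proof.* The variable $w=p(|x|^2-1)/2$ has mean $0$ and variance $\psi^2/2$, and $\mathbf Ew^4\le15(\mathbf Ew^2)^2$. By the Paley–Zygmund inequality, $w\ge c\psi$ with probability at least $c$. In that event $|x|^p\ge1+c\psi$.

By (7) and Markov's inequality, with probability at least $1-c/2$,
$$\mathbb E|\langle\tilde u_i,x\rangle|^p+\mathbb E|\langle\tilde v_j,x\rangle|^p\le C\gamma^pe^{-pt_0^2/10}.$$
When both events hold, apply the triangle inequality to (5). ∎

Since $\gamma^2C^{2/p}=\gamma^2+O(1)$, Lemmas 10 and 11 give cost $(\gamma^2+O(1))\lambda$ for large $p$. Lemma 9 gives the same for bounded $p$. By Proposition 7, this proves the ratio $\gamma_p^2+C$ for all $p>2$.

## 5 Removing the additive constant

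Two losses remain in a critical instance. The triangle inequality does not use the slack in $\varphi$. Also, for a Gaussian $x$, the two factors in (5) can be strongly correlated, which inflates the $p$th moment of their product. The next proposition avoids both.

**Proposition 12.** *For every $C_1\ge3$ there are positive constants $c_1,C_2,p_1$ such that the following holds for $p\ge p_1$. Let $\Sigma\succeq0$ have trace $1$ and $\psi=p|\Sigma|_2\le C_1$. Let $\mathbb E\,u_iu_i^T\preceq2I$ and $\mathbb E\,v_jv_j^T\preceq2I$. Suppose that all $\alpha_i=u_i^T\Sigma u_i$ and $\alpha_j=v_j^T\Sigma v_j$ are at most $1+C_1/p$. Given offsets $a_{ij}$, put*
$$\chi=\mathbb E\alpha_i^{p/2}+\mathbb E\alpha_j^{p/2}-2,\qquad\mathcal E=\mathbb E\min(1,a_{ij}^2)+\mathbb E\big[\mathbf 1_{|a_{ij}|>12}(|a_{ij}|/2)^p\big],$$
*and suppose $\chi,\mathcal E\le C_1/p$. Then for $0<\eta<1/4$ one can find $x\ne0$ with*
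$$\big\|a_{ij}+\langle u_i,x\rangle\langle v_j,x\rangle/|x|^2\big\|_p^p\le\gamma^{2p}\Big(1+C_2\big(\chi-c_1\psi^2+C_2\mathcal E\big)_++C_2\eta\Big).$$
*The time is polynomial in the dimensions, $1/\eta$, and the magnitudes of the data.*

In its proof, $C$ depends only on $C_1$. We use three large constants, chosen in the order $P_1$, then $R$, then $P_2\ge P_1$. The symbol $C'$ may depend on all of them, and $p_1$ is chosen last.

### 5.1 Scalar estimates

Let $c_p=p^{p/2}/\gamma^p$, so $1\le c_p\le e^{p/2}$. With $t=|y|/\sqrt p$, define the convex functions
$$Y(y)=c_pt^p=\frac{|y|^p}{\gamma^p},\qquad W(y)=1+c_pt^{p-2},\qquad Z(y)=c_p^29^{-p}t^{4p},\qquad U(w)=\frac{|w|^p}{\gamma^{2p}}.$$
Then $Y''=(p-1)(W-1)$, $U(yz)=Y(y)Y(z)$, and $U'(yz)=Y'(y)Y'(z)/p$.

**Lemma 13.** *Let $g_1,g_2$ be centered jointly Gaussian variables with variances at most $1+C_1/p$.*

*(a) Each $h\in\{W,1+Y\}$ satisfies $|h'|\le2\sqrt p\,h$. If $|\mathbf Eg_1g_2|\le R/p$, then any two such functions satisfy*
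$$\mathbf E\,h_1(y+g_1)h_2(z+g_2)\le e^{4R}\,\mathbf Eh_1(y+g_1)\,\mathbf Eh_2(z+g_2).$$

*(b) We have $|U'|\le4(1+U)$ and $|U'''|\le4U''+64(e/4)^p$. For $|a|\le13$,*
$$U(w+a)\le U(w)+aU'(w)+Ca^2(1+U(w)).$$

*(c) $Y(y)Y(z)\le81W(y)W(z)+Z(y)+Z(z)$.*

*(d) $\mathbf EY(g_1)\le C$, $\mathbf EW(g_1)\le C$ and $\mathbf EZ(g_1)\le1$. For $|a|>12$, $\ \mathbf E\,U(|a|+g_1^2+g_2^2)\le(|a|/2)^p$.*

*Proof.* (a) For $t\ge1/2$, lowering the power of $t$ by one costs at most a factor $2$. For $t\le1/2$ we have $c_pt^{p-3}\le1$. This proves the derivative bound. By Gaussian interpolation, the derivative of $\mathbf Eh_1h_2$ with respect to the covariance is $\mathbf Eh_1'h_2'$. Its absolute value is at most $4p\,\mathbf Eh_1h_2$, and we integrate from covariance zero.

(b) For $|w|\ge p/4$, each differentiation costs at most a factor $4$, and $(|w|+13)^{p-2}\le e^{52}|w|^{p-2}$. For $|w|\le p/4$, the bound $\gamma^2\ge p/e$ gives $|U^{(h)}(w)|\le4^h(e/4)^p$ for $h\le3$, and $U''(|w|+13)\le1$. Taylor's theorem gives the last claim.

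(c) If $|y|,|z|\le3\sqrt p$, use $Y\le9W$. Otherwise the larger argument has $t\ge3$, and $c_p^2t^{2p}\le c_p^29^{-p}t^{4p}$.

(d) The first two bounds follow from $\gamma_p^p=(p-1)\mathbf E|g|^{p-2}$. Stirling's formula gives $\mathbf EZ(g_1)\le C(16/(9e))^p$. It also gives $\gamma_{2p}^2=(2+o(1))\gamma^2$. So, by Minkowski's inequality, the last expectation is at most $(|a|/\gamma^2+4.5)^p$. ∎

### 5.2 The potential

Write $y_i=\langle u_i,x\rangle$, $z_j=\langle v_j,x\rangle$ and $\rho_{ij}=u_i^T\Sigma v_j$. Note that $\mathbb E\rho_{ij}^2\le4\psi^2/p^2$. Call a pair $(i,j)$

- *large* if $|a_{ij}|>12$;
- *high* if it is not large and $|\rho_{ij}|>R/p$;
- *low* otherwise.

Let $L=4C_1$ and $c_0=1/(40L)$, and set
$$r(x)=\exp\Big(\frac{p(|x|^2-1)}{2L}\Big),\qquad F(r)=2+2L(r-1)-(r-1)^2\le L^2+2,$$
$$\ell_{ij}(w)=a_{ij}U'(w)+P_2a_{ij}^2(1+U(w)).$$
Define
$$\begin{aligned}\mathcal G(x)=\mathbb E\Big[&Y(y_i)+Y(z_j)+\mathbf 1_{\rm low}\,\ell_{ij}(y_iz_j)+P_1\mathbf 1_{\rm high}\big(Z(y_i)+Z(z_j)\big)\\&+P_1\mathbf 1_{\rm large}\,U(|a_{ij}|+y_i^2+z_j^2)\Big]-F(r(x)).\end{aligned}$$

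Let $\xi\sim N(0,\Sigma)$ and $0\le\tau\le1$. Put $W_i=\mathbf E\,W(y_i+\sqrt\tau\langle u_i,\xi\rangle)$ and $X_1=\mathbb E\,\mathbf E\,Y(y_i+\sqrt\tau\langle u_i,\xi\rangle)$. Define $W_j$ and $X_2$ in the same way for columns. The potential is
$$\Phi(x,\tau)=\mathbf E\,\mathcal G(x+\sqrt\tau\,\xi)+P_1\mathbb E\big[\mathbf 1_{\rm high}W_iW_j\big]+c_0(1+\tau)p^2x^T\Sigma x .$$
The middle term treats the two factors of a high pair as independent. We will move from $(0,1)$ to a point $(x,0)$.

**Lemma 14.** $\Phi(0,1)\le\chi-8c_0\psi^2+C'\mathcal E$.

*Proof.* The $Y$ terms contribute $2+\chi$. The high pairs have measure at most $4\psi^2/R^2$. By Lemma 13(d), they contribute at most $CP_1\psi^2/R^2\le c_0\psi^2$, and the large pairs contribute at most $P_1\mathcal E$.

Consider a low pair, with $g_1=\langle u_i,\xi\rangle$ and $g_2=\langle v_j,\xi\rangle$. Lemma 13 gives $\mathbf E\,U(g_1g_2)\le C'$. The quantity $\mathbf E\,Y'(g_1)Y'(g_2)$ vanishes at covariance zero. Its derivative in the covariance is $\mathbf E\,Y''(g_1)Y''(g_2)\le C'p^2$. Hence $|\mathbf E\,U'(g_1g_2)|\le C'p|\rho_{ij}|$. By Cauchy–Schwarz, the low pairs contribute at most
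$$C'(\psi\sqrt{\mathcal E}+\mathcal E)\le c_0\psi^2+C'\mathcal E.$$

Finally, if $0\le q\le1/(4\|\Sigma\|_{\rm op})$, the chi-square generating function gives
$$q^2|\Sigma|_2^2\le\log\mathbf E\,e^{q(|\xi|^2-1)}\le2q^2|\Sigma|_2^2 .$$
Take $q=p/(2L)$ and $q=p/L$. For $r=r(\xi)$ this yields $\mathbf Er\ge1+\psi^2/(4L^2)$ and $\mathbf E(r-1)^2\le\mathbf Er^2-1\le3\psi^2/L^2$. Since $L\ge12$, we get $\mathbf EF(r)\ge2+\psi^2/(4L)=2+10c_0\psi^2$. ∎

### 5.3 Descending on the potential

**Lemma 15.** *Suppose $\Phi(x,\tau)\le1$ and $X_1+X_2\le L^2+5$.*

*(a) We have $X_1+X_2+c_0p^2x^T\Sigma x\le L^2+4$, $\ |x|^2\le2$, and $\Phi\ge-C$.*

*(b) If $\nabla_x^2\Phi\succeq-\eta I$, then $\partial_\tau\Phi\ge-3c_0\psi^2-\eta/2$.*

*Proof.* (a) Lemma 13(b) gives $\ell_{ij}\ge-(4/P_2)(1+U)$. By Lemma 13(a), the low pairs contribute at least $-(4e^{4R}/P_2)(1+X_1)(1+X_2)$ to $\Phi$. This is at least $-1$ for large $P_2$. Thus
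$$1\ge\Phi\ge X_1+X_2-1+c_0p^2x^T\Sigma x-\mathbf EF .$$
This gives the first and third claims, and also $\mathbf EF\ge-2$. Jensen's inequality then gives $r(x)\le\mathbf Er\le C$, so $|x|^2\le2$.

(b) Let $\dot W_i$ be the derivative of $W_i$ in $y_i$, and define $\dot W_j$ likewise. Put
$$\mathcal K=P_1\mathbb E\big[\mathbf 1_{\rm high}\dot W_i\dot W_j(u_iv_j^T+v_ju_i^T)\big],\qquad D=\nabla_x^2\Phi-\mathcal K,$$
$$S=\mathbb E\,W_iu_iu_i^T+\mathbb E\,W_jv_jv_j^T.$$
The heat equation gives
$$\partial_\tau\Phi=\tfrac12\mathrm{tr}(\Sigma D)-c_0(1+\tau)\psi^2+c_0p^2x^T\Sigma x.\tag{8}$$

*Step 1: a lower bound on $D$.* The $Y$ terms contribute at least $(p-1)(S-4I)$ to $D$. The high pairs, the large pairs and the last term of $\Phi$ contribute positive semidefinite matrices, by convexity.

The Hessian of $F(r(x))$ is $\frac pL\,rF'\,I+\frac{p^2}{L^2}(rF'+r^2F'')\,xx^T$. Both coefficients in $r$ are bounded above. Since $\|\Sigma\|_{\rm op}\le C_1/p$, the smoothed Hessian is at most $C(pI+p^2xx^T)$.

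For a low pair, fix a direction in which $(y,z)$ changes at rates $(\bar y,\bar z)$. The second derivative of $\ell(yz)$ in this direction is
$$\ell''(yz)(z\bar y+y\bar z)^2+2\ell'(yz)\bar y\bar z.$$
Let $Q=z^2\bar y^2+y^2\bar z^2$. Then $(z\bar y+y\bar z)^2\le2Q$ and $2|yz\bar y\bar z|\le Q$. Lemma 13(b) and $4|a|-P_2a^2\le4/P_2$ give
$$\ell''\ge-(4/P_2)U''-C(e/4)^p.$$
Also $|\ell'|\le12U''+144P_2|U'|$, where $|U'|=|yz|U''/(p-1)$. Separate the case $|yz|\ge p/4$ from the case $|yz|<p/4$, in which $U''\le1$. This gives
$$2|\ell'\bar y\bar z|\le(C'/p)U''Q+12(\bar y^2+\bar z^2).$$
Finally, $U''Q=Y''(y)Y(z)\bar y^2+Y(y)Y''(z)\bar z^2$, and $y^2\le p(1+Y(y))$. So for large $p$ the second derivative is at least
$$-\frac{10p}{P_2}\Big[W(y)(1+Y(z))\bar y^2+W(z)(1+Y(y))\bar z^2\Big].$$
After smoothing, Lemma 13(a) shows that the low pairs contribute at least $-(10p/P_2)e^{4R}(1+X_1+X_2)S$. For large $P_2$ this is at least $-(p/4)S$. Altogether,
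$$pS\preceq2D+C(pI+p^2xx^T).\tag{9}$$

*Step 2: the negative part of $D$ is small.* Write $\tilde D=\Sigma^{1/2}D\Sigma^{1/2}$ and $\tilde S=\Sigma^{1/2}S\Sigma^{1/2}$. Let $d_+$ and $d_-$ be the sums of the absolute values of the positive and of the negative eigenvalues of $\tilde D$. Let $\Pi$ project onto its negative eigenspace. Put $\psi'=\psi+p^2x^T\Sigma x$, which is at most $C$ by part (a).

The Frobenius norm is monotone on positive semidefinite matrices. So (9) gives
$$p|\Pi\tilde S\Pi|_2\le C\psi',\qquad p|\tilde S|_2\le C(\psi'+d_+).$$
By the definition of high pairs,
$$\mathbb E[\mathbf 1_{\rm high}W_iW_j]\le(p/R)^2\,\mathbb E[W_iW_j\rho_{ij}^2]\le(p/R)^2|\tilde S|_2^2 .$$
Let $\Sigma'=\Sigma^{1/2}\Pi\Sigma^{1/2}$, which has trace at most $1$. In the same way, $\mathbb E[W_iW_j(u_i^T\Sigma'v_j)^2]\le|\Pi\tilde S\Pi|_2^2$.

Now use $D+\mathcal K\succeq-\eta I$, the bounds $|\dot W_i|\le2\sqrt p\,W_i$ and $|\dot W_j|\le2\sqrt p\,W_j$, and Cauchy–Schwarz:
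$$d_--\eta\le\mathrm{tr}(\Sigma'\mathcal K)\le8P_1p\cdot\frac pR|\tilde S|_2\cdot|\Pi\tilde S\Pi|_2\le\frac{CP_1}R\,\psi'(\psi'+d_+).$$
For large $R$ the coefficient of $d_+$ is at most $1$. Also $\psi'^2\le C(\psi^2+p^2x^T\Sigma x)$. Hence, for large $R$,
$$\mathrm{tr}(\Sigma D)=d_+-d_-\ge-2c_0(\psi^2+p^2x^T\Sigma x)-\eta .$$
Substituting this in (8) proves (b). ∎

**Algorithm 2** (Choosing the direction). Start from $(x,\tau)=(0,1)$, with a step size $\zeta$ such that $1/\zeta$ is an integer. While $\tau>0$:

1. If $\nabla_x^2\Phi$ has an eigenvalue below $-\eta$, move $x$ by $\zeta$ along a corresponding unit eigenvector. Choose the sign that makes the first-order change of $\Phi$ nonpositive.
2. Otherwise decrease $\tau$ by $\zeta$.

The derivatives of $\Phi$ can be computed from Gaussian integrals in at most two variables, together with a closed form for the $F$ term. On $|x|\le2$, those of order at most three are polynomially bounded. So, for an inverse-polynomial $\zeta$, the following hold at any point that satisfies the hypotheses of Lemma 15:

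- A move of the first kind lowers $\Phi$ by at least $\eta\zeta^2/4$.
- A move of the second kind raises $\Phi$ by at most $\zeta(3c_0\psi^2+\eta)$.
- Either move changes $X_1+X_2$ by at most $1$.

At the start, $X_1+X_2=2+\chi\le3$. By Lemma 14, Lemma 15(a) and induction, the hypotheses of Lemma 15 hold throughout, and
$$\Phi\le\epsilon_0:=\big(\chi-5c_0\psi^2+C'\mathcal E\big)_++\eta\le\tfrac12.\tag{10}$$
Since $\Phi\ge-C$, the algorithm stops after polynomially many moves.

### 5.4 The cost of the output

*Proof of Proposition 12.* Let $x$ be the output, so $\tau=0$, and let $r=r(x)$. Put $\mathcal L=\mathbb E[\mathbf 1_{\rm low}a_{ij}U'(y_iz_j)]$. Let $\mathcal P\ge0$ be the sum of all terms of $\Phi(x,0)$ that carry a factor $P_1$ or $P_2$. By (10),
$$X_1+X_2+\mathcal L+\mathcal P\le F(r)+\epsilon_0.\tag{11}$$
Lemma 13(b) and Cauchy–Schwarz give
$$|\mathcal L|\le4\sqrt{(1+X_1X_2)\mathcal P/P_2}\le C\sqrt{\mathcal P/P_1}.$$
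Hence $\mathcal P\le C$ and, for large $P_1$, $F(r)\ge-1$.

The latter forces $1-\frac3{2L}\le r\le C$. Thus $w=p(|x|^2-1)/2=L\log r$ satisfies $|w|\le C|r-1|\le C$, and in particular $x\ne0$. Let $h=|x|^p=\exp(w-O(w^2/p))$. Then
$$1/C\le h\le C,\qquad\big|h-|x|^2\big|\le C|r-1|,$$
and, by Bernoulli's inequality,
$$F(r)\le2r^L-(r-1)^2\le2h-\tfrac12(r-1)^2 .$$

Put $\mathcal Q=\mathcal P+\frac12(r-1)^2\le C$. For any $0<c\le1$, (11) gives $X_1+X_2\le2h-(\mathcal L+c\mathcal Q-\epsilon_0)$. By the AM–GM inequality,
$$X_1X_2\le h^2-h(\mathcal L+c\mathcal Q-\epsilon_0)+\tfrac34(\mathcal L^2+c^2\mathcal Q^2+\epsilon_0^2).\tag{12}$$

We must bound $\Omega=\mathbb E\,U(a_{ij}+y_iz_j/|x|^2)$. For a large pair, the summand is at most $U(|a_{ij}|+y_i^2+z_j^2)$. For any other pair it equals $h^{-2}U(y_iz_j+|x|^2a_{ij})$, and Lemma 13(b) applies because $|x|^2|a_{ij}|\le13$. On high pairs, we bound the resulting error terms by $C(1+U(y_iz_j))$ and use Lemma 13(c). This yields
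$$h^2\Omega\le X_1X_2+|x|^2\mathcal L+C\mathcal P/P_1.$$

Combine this with (12) and with the bound $\big|(|x|^2-h)\mathcal L\big|\le C\mathcal Q/\sqrt{P_1}$:
$$h^2(\Omega-1)\le\big(-ch+Cc^2+C/\sqrt{P_1}\big)\mathcal Q+C\epsilon_0 .$$
Choose $c$ small and then $P_1$ large, both depending only on $C_1$. The coefficient of $\mathcal Q$ is then negative, so $\Omega\le1+C\epsilon_0$. This is the claim, with $c_1=5c_0$. ∎

*Proof of Theorem 1.* The ratio $\gamma_p^2+C$ was proved in Section 4. By Proposition 7 and Lemma 10, it remains to round critical instances at cost $(\gamma^2+O(\eta))\lambda$ for large $p$.

Suppose first that the fraction in Lemma 11 is at most $e^{-7}\lambda^{p/2}$. Then that lemma gives cost at most $4\lambda+\gamma^2e^{-14/p}\lambda$. This is at most $\gamma^2\lambda$ for large $p$, because $14/e>4$.

Otherwise $\psi$, $pt_0^2$ and $\lambda^p$ are all bounded by an absolute constant. We apply Proposition 12 on the range of $J$, with the vectors $\tilde u_i,\tilde v_j$ and the offsets $a_{ij}+b_{ij}$. By (7),
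$$\chi\le C\psi^2/p-c\,pt_0^2 .$$
If $|a_{ij}+b_{ij}|>12$, then $|a_{ij}|>9$ and $|a_{ij}+b_{ij}|/2\le2|a_{ij}|/3$. So (6) and the definition of $\varphi$ give
$$\mathcal E\le C(\lambda^p-1)/p+C(t_0^2+\psi^2/p^2).$$
The hypotheses of Proposition 12 therefore hold with an absolute constant $C_1$. The data are polynomially bounded in $1/\min_i\mu_i$ and $1/\min_j\nu_j$.

For large $p$, the negative terms $-c\,pt_0^2$ and $-c_1\psi^2$ absorb all other terms involving $t_0$ and $\psi$. Hence $\chi-c_1\psi^2+C_2\mathcal E\le C(\lambda^p-1)/p$. By (5),
$$\text{cost}^p\le\gamma^{2p}\big(1+C(\lambda^p-1)/p+C\eta\big)\le\gamma^{2p}(\lambda^p+C\eta).$$
Since $\lambda\ge1$, taking $\eta$ small completes the proof. ∎

## 6 A lower bound for $k$-$\mathsf{LRA}_p$

For $B\in\mathbb R^{n\times d}$, let $\omega_p(B)=\min_{|x|=1}|Bx|_p$. Guruswami, Raghavendra, Saket and Wu [9] proved that, for every fixed $2<p<\infty$ and $\varepsilon>0$, it is NP-hard to approximate $\omega_p(B)$ within a factor $(1-\varepsilon)\gamma_p$. We may assume that $B$ has rank $d$, since otherwise $\omega_p(B)=0$. Theorem 2 then follows from the next lemma, whose proof is the classical Borsuk–Ulam argument for widths.

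**Lemma 16.** *If $A=BB^T$ and $k=d-1$, then $\mathrm{opt}=\omega_p(B)^2$.*

*Proof.* For a unit vector $x$, the matrix $B(I-xx^T)B^T$ has rank $d-1$ and error $|Bx|_p^2$. This gives the upper bound.

For the lower bound, let $q=p/(p-1)$. For a unit vector $x$, let $w(x)$ be the solution of $B^Tw=x$ of least $\ell_q$ norm. By strict convexity, $w(x)$ is unique, continuous and odd. By duality,
$$|w(x)|_q=\max\{\langle x,y\rangle:|By|_p\le1\}\le1/\omega_p(B).$$
The map $x\mapsto A^\star w(x)$ is odd and continuous, and it sends $S^{d-1}$ into a space of dimension at most $d-1$. By the Borsuk–Ulam theorem it vanishes at some $x$. For this $x$,
$$\omega_p(B)\le|Bx|_p=|\Delta w(x)|_p\le|\Delta|_p\,|w(x)|_q\le\mathrm{opt}/\omega_p(B).\qquad∎$$

## 7 Conclusions

The best polynomial-time ratio for $k$-$\mathsf{LRA}_p$ is $\gamma_p^2$ for all sufficiently large finite $p$, unless $\mathrm{NP}\subseteq\mathrm{BPP}$. For every other finite $p>2$ it lies within an additive constant of that value.

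We conjecture that it equals $\gamma_p^2$ for all $2<p<\infty$, but we have not proved this. Proposition 7 holds in the whole range. It would therefore suffice to round every fractional instance at cost $(\gamma_p^2+\eta)\lambda$.
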